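\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\rr}{\mathbb R}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{trdeg}

\title{Transcendence of Raynaud's strict $1$-motives}
\author{Claude}
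\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Fix a prime $p$ and embeddings $\Qb\subset\Qb_p\subset\Cp$, and let $M$ be a $1$-motive over $\Qb$. By a rigid analytic construction, Raynaud \cite{Ra} attaches to $M$ a strict $1$-motive $M'$ over a $p$-adic field, with the same Barsotti-Tate group. He splits $M'$ into a part given by the geometric monodromy and a part with good reduction. Bertapelle, Candilera and Cristante \cite{BCC} show that these two parts give the two data which describe Kato's logarithmic Barsotti-Tate group. The first part is defined over $\Qb$. We ask whether the second can be.

For an elliptic curve with multiplicative reduction, $M'$ is given by the Tate period $q$. Its transcendence is the Mahler--Manin conjecture, proved in \cite{BDGP}; it implies that the $\mathcal L$-invariant of the curve is not zero. Nesterenko \cite{Ne,NP} strengthened this to a statement of algebraic independence. Both proofs rely on $q$-expansions in one variable; see \cite{Fo} for the programme of extending them to higher dimension.

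Let $A\ne0$ be an abelian variety over $\Qb$ of dimension $g$ and toric rank $t$ at $p$, and let $\varphi\colon G\to A$ be its rigid uniformization. We assume that no simple factor of $A$ has potentially good reduction at $p$. Our first result is a Mahler--Manin theorem for $1$-motives of any dimension.

\begin{thmA}
Let $M$ be a $1$-motive over $\Qb$ with abelian part $A$. Unless $A$ is a direct summand of $M$ up to isogeny, the strict $1$-motive $M'$ is not defined over $\Qb$.
\end{thmA}

It follows from a bound for the algebraic points on the graph of $\varphi$.

\begin{thmB}
If $G$ is defined over $\Qb$, the group $\{x\in G(\Qb):\varphi(x)\in A(\Qb)\}$ has rank at most $t$.
\end{thmB}

The last result concerns algebraic independence.

\begin{thmC}
If $G$ and the isomorphism $d\varphi\colon\Lie G\to\Lie A$ are defined over an algebraically closed field $k\subset\Qb_p$, then
\[ \trdeg_\qq k\ \ge\ \frac gt-\frac12 . \]
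In particular $\trdeg_\qq k\ge g$ for every simple $A$ of toric rank one.
\end{thmC}

We do not settle the case $M=A$ with $g\ge2$. It would require a strict inequality in Theorem B, and the method stops exactly there (Remark \ref{rem.limit}).

For $g=1$, Theorem B is the $p$-adic analogue of a theorem of Ramachandra on functions with a common period \cite{Rm}, and Theorem C is due to Bertrand \cite{Be}. The general results on analytic subgroups, such as those of Waldschmidt \cite{Wa}, regard the graph of $\varphi$ as a subgroup with $g$ parameters. The point of this paper is that it behaves like one with $t$ parameters, because $G$ is a torus bundle over a proper variety. We know of no earlier lower bound in the situation of Theorem C that grows with $g$. Results on complex periods and on $p$-adic logarithms of algebraic numbers were announced by OpenAI in December 2026. We know them only through \cite{Fe,Xi} and do not use them; as far as we can tell they do not concern rigid uniformization.

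Section 1 recalls the uniformization. Section 2 contains two analytic estimates. Section 3 proves Theorems B and A by Schneider's method, with Laurent's interpolation determinants \cite{La}. Section 4 proves Theorem C by means of two theorems of Philippon.

\section{$1$-motives and uniformization}

The toric rank $t(A)$ of an abelian variety over $\Cp$ is the dimension of the torus in its semistable reduction. It is additive in exact sequences and invariant under isogeny. It vanishes exactly when $A$ has good reduction.

\begin{definition}
An abelian variety over $\Cp$ has \emph{no good factor} if none of its nonzero abelian subvarieties has good reduction. A semi-abelian variety $H$ over $\Cp$ is \emph{good} if its abelian quotient has good reduction; we then write $t(H)$ for the dimension of its torus. Over a subfield of $\Cp$ these terms refer to the base change.
\end{definition}

Connected subgroups and quotients of a good semi-abelian variety are good.

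\begin{lemma}\label{lem.product}
If $H$ is good and $A$ has no good factor, every connected algebraic subgroup $E'$ of $H\times A$ is a product $H_1\times A_1$.
\end{lemma}
\begin{proof}
Let $H_1,A_1$ be the projections of $E'$ and let $A_2=E'\cap A$. The abelian variety $A_1/A_2$ is a quotient of $H_1$, so it has good reduction. It is also isogenous to an abelian subvariety of $A$. Hence it is zero.
\end{proof}

\subsection{The uniformization}

Line bundles on abelian varieties are rigidified at the origin and carry their canonical, or cubical, metrics (see \cite{BG}, Chapter 9). In the case of good reduction these metrics come from integral models.

Let $0\to T\to H\xrightarrow{\pi}B\to0$ be good, and identify the character group $X$ of $T$ with $\zz^t$. Each $\mu\in X$ gives by push-out a line bundle $P_\mu\in\mathrm{Pic}^0(B)$ and a nowhere vanishing section $e_\mu$ of $\pi^*P_\mu$, of weight $\mu$ under $T$. Both are multiplicative in $\mu$. The formula
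\[ \|e_\mu(x)\|=e^{-\langle\mu,\val x\rangle} \]
defines a homomorphism $\val\colon H(\Cp)\to\mathrm{Hom}(X,\rr)=\rr^t$, functorial in $H$. We put
\[ |\mu|=\sum_i|\mu_i|,\qquad H_r=\{x\in H(\Cp):\max_i|(\val x)_i|\le r\}. \]

Now let $A$ be an abelian variety over a finite extension of $\qq_p$. After a further finite extension the following facts hold; see \cite{BL}, and \cite{Gu}, \S4 for the metrics.

\begin{itemize}
\item[(U1)] There are a good semi-abelian variety $\pi\colon G\to B$, with $t(G)=t(A)=t$, and a surjective \'etale analytic homomorphism $\varphi\colon G\to A$, functorial in $A$. The map $\val$ sends $Y=\ker\varphi$ isomorphically onto a lattice of $\rr^t$. Up to normalization, $\val|_Y$ is the geometric monodromy.
\item[(U2)] For an ample line bundle $\cN$ on $A$ there are a line bundle $\cM$ on $B$ and an isomorphism $\varphi^*\cN\cong\pi^*\cM$. The logarithm of the ratio of the two metrics at $x$ is a polynomial of degree at most $2$ in $\val x$.
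\item[(U3)] The dual variety $A^\vee$ is uniformized by the dual $1$-motive $[X\to G^\vee]$, where $G^\vee=\mathrm{Ext}^1([Y\to G],\Gm)$. The map $\varphi^\vee\colon G^\vee\to A^\vee$ sends an extension to its quotient by $Y$.
\end{itemize}

\subsection{The strict $1$-motive}\label{sec.strict}

Let $M=[\Lambda\to J]$ be a $1$-motive, where $J$ is an extension of $A$ by a torus $T_J$. The analytic group $J'=J\times_AG$ is a good semi-abelian variety with $J'/T_J=G$. The group $\Lambda'=\Lambda\times_JJ'$ is an extension of $\Lambda$ by $Y$. Raynaud's \emph{strict $1$-motive} is
\[ M'=[u'\colon\Lambda'\to J'] \]
(\cite{Ra}, 4.2; see also \cite{NSZ}). We say that an object over $\Qb_p$ is \emph{defined over} an algebraically closed subfield if it is isomorphic to a base change from that subfield. Algebraic subgroups of a semi-abelian variety are determined by their torsion points. So they, and the corresponding quotients, are defined over any such field over which the variety is.

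\begin{remark}
Choose a uniformizer $\varpi$ which is algebraic over $\qq$. In Raynaud's decomposition $u'=u^1_\varpi+u^2_\varpi$ (\cite{Ra}, 4.5.1), the values of $u^2_\varpi$ are points of the torus whose coordinates are powers of $\varpi$. Thus $M'$ is defined over $\Qb$ if and only if the $1$-motive $u^1_\varpi$ is. This $1$-motive has good reduction and, by \cite{BCC}, it gives the classical part of the logarithmic Barsotti-Tate group of $M$.
\end{remark}

\section{Fourier expansions}

In this section $0\to T\to H\xrightarrow{\pi}B\to0$ is good, with $t=t(H)\ge1$ and $b=\dim B$.

Let $\cQ$ be a line bundle on $B$. An analytic section $F$ of $\pi^*\cQ$ on $H$ has an expansion
\[ F=\sum_{\mu\in X}\pi^*F_\mu/e_\mu,\qquad F_\mu\in H^0(B,\cQ\otimes P_\mu), \]
which converges on each $H_r$, and
\begin{equation}\label{eq.cauchy}
\|F\|_r:=\sup_{x\in H_r}\|F(x)\|=\max_\mu\ \|F_\mu\|\,e^{r|\mu|}.
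\end{equation}
Here $\|F_\mu\|$ is the supremum norm on $B$. Indeed, cover the formal model of $B$ by affine open sets on which $\cQ$ and the $P_\mu$ are trivial. Over each of them $H$ is a product with $T$, the expansion is a Laurent series, and \eqref{eq.cauchy} is the formula for its Gauss norm.

For fixed line bundles $\cQ_0,\cQ$ there is a constant $c$ such that
\begin{equation}\label{eq.h0}
\dim H^0(B,\cQ_0\otimes\cQ^n\otimes P_\mu)\le c\,n^b\qquad(n\ge1,\ \mu\in X).
\end{equation}
To see this, tensor $\cQ_0$ and $\cQ$ with effective line bundles so that they become ample, and apply Riemann--Roch.

\begin{lemma}\label{lem.det}
Suppose that $\dim H^0(B,\cQ\otimes P_\mu)\le d$ for all $\mu$. Let $F_1,\dots,F_N$ be analytic sections of $\pi^*\cQ$, let $x_1,\dots,x_N\in H_{r/2}$, and let $Q\ge0$ satisfy $d(2Q+1)^t\le N/2$. Then
\[ \|\det(F_j(x_i))\|\le e^{-NQr/4}\prod_j\|F_j\|_r . \]
\end{lemma}
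\begin{proof}
Expand each $F_j$. The determinant becomes a convergent sum of determinants indexed by $(\mu_1,\dots,\mu_N)$, in which $F_j$ is replaced by its term of index $\mu_j$. By \eqref{eq.cauchy} that term has norm at most $\|F_j\|_re^{-r|\mu_j|/2}$ on $H_{r/2}$.

If one value occurs more than $d$ times among the $\mu_j$, the corresponding columns are linearly dependent. So in a nonzero summand at least $N/2$ of the $\mu_j$ satisfy $|\mu_j|>Q$. The ultrametric inequality gives the result.
\end{proof}

\begin{lemma}\label{lem.box}
Put $g=b+t$. Suppose that $H$ and $\cQ$ are defined over a finite extension $K$ of $\qq_p$ which splits $T$. Let $X_0,\dots,X_{2g}$ be analytic sections of $\pi^*\cQ$ over $K$ with $\|X_i\|_r\le e^{c_0(1+r^2)}$ for some $c_0>0$ and all $r\ge0$. Let
\[ 1<\beta<1+\frac{2(g+1)}{t+2}. \]
For every large $n$ there is a nonzero form $P$ of degree $n$, with integer coefficients of absolute value at most $e^{n^2}$, such that
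\[ \|P(X_0,\dots,X_{2g})\|_0\le e^{-n^\beta}. \]
\end{lemma}
\begin{proof}
Put $U=n^\beta$. For any form $P$ of degree $n$ over $\zz$, the section $F=P(X_0,\dots,X_{2g})$ of $\pi^*\cQ^n$ satisfies $\|F\|_r\le e^{c_0n(1+r^2)}$. Taking $r=|\mu|/(2c_0n)$ in \eqref{eq.cauchy} gives
\[ \|F_\mu\|\le\exp\Big(c_0n-\frac{|\mu|^2}{4c_0n}\Big). \]
This is at most $e^{-U}$ when $|\mu|\ge c\sqrt{nU}$, for a suitable constant $c$.

By \eqref{eq.h0}, the remaining $F_\mu$ form a vector of norm at most $e^{c_0n}$ in a normed $K$-vector space of dimension $D=O(n^b(nU)^{t/2})$. The ball of radius $e^{c_0n}$, modulo the ball of radius $e^{-U}$, is an $\mathcal O_K$-module with $D$ generators which is killed by $p^{O(U)}$. It therefore has at most
\[ \exp O(DU)=\exp O\big(n^{g-t/2+\beta(1+t/2)}\big) \]
elements. The hypothesis on $\beta$ says that the exponent of $n$ is less than $2g+2$.

There are at least $\exp(n^{2g+2}/(2g)!)$ forms with integer coefficients in $[0,e^{n^2}]$. For large $n$ two of them have the same class, and we take their difference.
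\end{proof}

\section{Algebraic points of the uniformization}

\begin{theorem}\label{thm.rank}
Let $A$ be a simple abelian variety over $\Qb$ with $t(A)>0$. Let $H$ be a semi-abelian variety over $\Qb$, embedded in $G$ over $\Qb_p$. Then
\[ \Gamma_H=\{x\in H(\Qb):\varphi(x)\in A(\Qb)\} \]
has rank at most $t(H)$.
\end{theorem}

The proof occupies the next three subsections. Suppose that $H$ is a counterexample of smallest dimension. Until the end of the proof, $T,B,X,\pi,t,b$ refer to $H$, and $g=\dim A$. Thus $b+t\le g$.

We have $t\ge1$. Otherwise $H$ would be a nonzero abelian variety with good reduction, and $\varphi|_H$ would be algebraic and surjective. By (U1) and the functoriality of $\val$, the group $Y\cap H$ is discrete in a real vector space of dimension $t$. Hence
\begin{equation}\label{eq.kernel}
\rk(Y\cap H)\le t .
\end{equation}
Property (U2) holds on $H$ by restriction.

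Choose independent elements $\gamma_0,\dots,\gamma_t$ of $\Gamma_H$. Let $\Gamma$ be the group they generate, and let $\Gamma(S)$ be the set of sums $\sum s_i\gamma_i$ with $|s_i|\le S$. Put
\[ E=H\times A,\qquad h=\dim E,\qquad \iota=(\mathrm{id},\varphi)\colon H\to E . \]

\subsection{Sections of small height}

Fix symmetric very ample line bundles $\cL$ on $B$ and $\cN$ on $A$. Fix a nonzero section $\theta$ of $\cL$ and algebraically independent sections $\sigma_0,\dots,\sigma_g$ of $\cN$. Write $\tau_a$ for the translation by $a$. Since $X$ is free and $\cL$ is ample, there is a homomorphism $a\colon X\to B(\Qb)$ with $\tau_{a(\lambda)}^*\cL\otimes\cL^{-1}\cong P_\lambda$.

Let $K_0$ be a number field over which all these data, the characters of $T$ and the points $\iota(\gamma_i)$ are defined. Let $v$ be its place given by $K_0\subset\Cp$. We give the places $w$ their usual weights $n_w>0$. The N\'eron--Tate height of a point for $\cL$ is then $-\sum_wn_w\log\|s\|_w$, for any nonzero element $s$ of the fibre of $\cL$ at that point.

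For $\lambda\in X$, the isomorphism of rigidified bundles
\[ \tau_{a(\lambda)}^*\cL\otimes\cL_{a(\lambda)}^{-1}\cong\cL\otimes P_\lambda \]
is an isometry at every place, because the metrics are cubical. Choose a nonzero $K_0$-rational element $\epsilon_\lambda$ of the line $\cL^{-1}_{a(\lambda)}$. Then $s_\lambda=\tau_{a(\lambda)}^*\theta\otimes\epsilon_\lambda$ is a nonzero section of $\cL\otimes P_\lambda$, and
\begin{equation}\label{eq.eps}
\|s_\lambda\|_w=\|\theta\|_w\|\epsilon_\lambda\|_w,\qquad
\sum_wn_w\log\|\epsilon_\lambda\|_w=\hat h_\cL(a(\lambda))=O(|\lambda|^2).
\end{equation}

Let $m$ and $S$ be positive integers and put $n=m^2$. We shall first take $m$ large, and then $S$ large in terms of $m$. Consider the following sections of $\pi^*\cL\boxtimes\cN^n$ on $E$:
\[ F_{\lambda,\sigma}=(\pi^*s_\lambda/e_\lambda)\boxtimes\sigma . \]
Here $|\lambda|\le mS$, and $\sigma$ is a monomial of degree $n$ in $\sigma_0,\dots,\sigma_g$. They are linearly independent, since different $\lambda$ give different weights under $T$. Their number $N$ lies between two positive constant multiples of $(mS)^tn^g$.

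\subsection{A zero estimate}

The next proof follows the usual pattern of zero estimates on group varieties, due to Masser, W\"ustholz and Philippon (see \cite{Ph1}). We include it because we need degrees in which $S$ occurs only to the power $t$.

\begin{lemma}\label{lem.zero}
Fix $m$. If $S$ is large, no nonzero $\Qb$-linear combination $F$ of the $F_{\lambda,\sigma}$ vanishes on $\iota(\Gamma(hS))$.
\end{lemma}
\begin{proof}
Let $\bar H=H\times^T(\mathbb P^1)^t$ and $\bar E=\bar H\times A$. The group $E$ acts on $\bar E$, and preserves numerical classes because it is connected.

The boundary of $\bar H$ is $D=\sum_{i=1}^t(D_i^0+D_i^\infty)$. The divisors $D_i^0$ and $D_i^\infty$ are disjoint. They are numerically equivalent, since their difference comes from $\mathrm{Pic}^0(B)$. So they are nef with numerically trivial square, and $D^{t+1}$ is numerically trivial. Moreover $D$ is ample relative to $B$. It follows that
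\[ \cD=(\mathcal O(mSD)\otimes\pi^*\cL)\boxtimes\cN^n \]
is ample, and that $\cD^h\le c(m)S^t$. The section $F$ extends to a section of $\cD$.

Write $\deg$ for the degree of the closure in $\bar E$ with respect to $\cD$. For a connected subgroup $E'=H_1\times A_1$ we have
\begin{equation}\label{eq.degree}
\deg E'\ge S^{t(H_1)} .
\end{equation}
Indeed, all terms in the expansion of this degree are nonnegative integers. The term containing $(mSD)^{t(H_1)}$ is positive, because the fibres of $E'\to B\times A$ have dimension $t(H_1)$ and $D$ is ample on their closures.

Suppose that $F$ vanishes on $\iota(\Gamma(hS))$, and put
\[ Z_j=\{x\in E: F(x+\iota\gamma)=0\text{ for all }\gamma\in\Gamma(jS)\}. \]
Then $E\ne Z_0\supset Z_1\supset\dots\supset Z_h\ni0$. So $\dim Z_j=\dim Z_{j+1}$ for some $j<h$. Let $V$ be a component of $Z_{j+1}$ of this dimension, and let $E'\ne E$ be the identity component of its stabilizer. The set
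\[ Z=\{x\in E:V+x\subset Z_j\} \]
contains $\iota(\Gamma(S))$. It is a finite union of cosets of $E'$, because each such $V+x$ is a component of $Z_j$.

The set $Z$ is also an intersection of translates of the divisor of $F$. Cut $\bar E$ successively by these translates. At each step a component either remains, or is replaced by components whose degrees add up to at most its own. So the degrees of the components of $Z$ add up to at most $\cD^h$.

By Lemma \ref{lem.product}, $E'=H_1\times A_1$. We claim that $\Gamma\cap\iota^{-1}(E')$ has rank at most $t(H_1)$. If $H_1\ne H$, this is the minimality of $H$. If $H_1=H$, then $A_1=0$ because $A$ is simple, and it is \eqref{eq.kernel}. Hence $\iota(\Gamma(S))$ meets at least $S^{t+1-t(H_1)}$ cosets of $E'$. With \eqref{eq.degree} we obtain $S^{t+1}\le c(m)S^t$, which is false for large $S$.
\end{proof}

\subsection{The determinant}

\begin{proof}[Proof of Theorem \ref{thm.rank}]
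By Lemma \ref{lem.zero} there are $x_1,\dots,x_N\in\Gamma(hS)$ such that
\[ \Delta=\det\big(F_{\lambda,\sigma}(\iota x_i)\big)\in\bigotimes_i\big(\cL_{\pi x_i}\otimes\cN^n_{\varphi x_i}\big) \]
is not zero. Below, all constants are independent of $m$ and $S$. Since heights are quadratic,
\begin{equation}\label{eq.product}
\sum_wn_w\log\|\Delta\|_w=-\sum_i\big(\hat h_\cL(\pi x_i)+n\hat h_\cN(\varphi x_i)\big)\ge-cNm^2S^2 .
\end{equation}
Put $\eta_w=\sum_{(\lambda,\sigma)}\log\|\epsilon_\lambda\|_w$. By \eqref{eq.eps},
\begin{equation}\label{eq.eta}
\sum_wn_w\eta_w\le cNm^2S^2 .
\end{equation}

At any place $w$, the function $\log\|e_\lambda(x)\|_w$ is bilinear on $X\times\Gamma$, since the canonical metric on $P_\lambda$ is compatible with the group law. It vanishes for almost all $w$. The supremum norms of $\theta$ and of the $\sigma_i$ are at most $1$ for almost all $w$. Expanding the determinant, and using $\log N!\le cNm^2S^2$ at the infinite places, we get
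\begin{equation}\label{eq.trivial}
\log\|\Delta\|_w\le\eta_w+c_wNm^2S^2,\qquad c_w=0\text{ for almost all }w .
\end{equation}

At $v$ we use (U2) to regard $\iota^*F_{\lambda,\sigma}$ as an analytic section of $\pi^*(\cL\otimes\cM^n)$ on $H$. For $r\ge S$ we have $|\lambda|r\le nr^2$, and so
\[ \log\|\iota^*F_{\lambda,\sigma}\|_r\le\log\|\epsilon_\lambda\|_v+c_1m^2r^2 \]
with $c_1>0$. By \eqref{eq.h0} we may take $d=cn^b$ in Lemma \ref{lem.det}. As $g-b\ge t$, the quotient $N/d$ is at least a positive constant times $(m^3S)^t$. For large $m$ we may therefore take $Q=c_2m^3S$, with $c_2>0$.

Choose $r=\delta mS$ with $\delta=c_2/(8c_1)$. If $m$ is large, then $r\ge S$ and all the $x_i$ lie in $H_{r/2}$. Lemma \ref{lem.det} bounds the logarithm of the norm of $\Delta$, for the metric of $\pi^*(\cL\otimes\cM^n)$, by
\[ \eta_v+N\Big(c_1\delta^2-\frac{c_2\delta}{4}\Big)m^4S^2=\eta_v-c_1\delta^2Nm^4S^2 . \]
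By (U2), returning to the metric of $\cN$ changes this by $O(Nm^2S^2)$. Thus
\begin{equation}\label{eq.small}
\log\|\Delta\|_v\le\eta_v-c_1\delta^2Nm^4S^2+cNm^2S^2 .
\end{equation}

Sum \eqref{eq.small} and the inequalities \eqref{eq.trivial} for $w\ne v$, with the weights $n_w$. Comparison with \eqref{eq.product} and \eqref{eq.eta} gives $m^4=O(m^2)$. This is false for large $m$.
\end{proof}

\subsection{Application to $1$-motives}

We return to the notation of Section 1.

\begin{proof}[Proof of Theorem B]
Choose an isogeny $A\to\prod A_i$ over $\Qb$, with the $A_i$ simple. It lifts to an isogeny $G\to\prod G_i$. Each $G_i$ is a quotient of $G$, so $G_i$ and $G\to G_i$ are defined over $\Qb$. The induced map $\Gamma_G\to\prod\Gamma_{G_i}$ has finite kernel. Theorem \ref{thm.rank} gives $\rk\Gamma_G\le\sum t(G_i)=t$.
\end{proof}

\begin{corollary}\label{cor.point}
Let $A$ be defined over $\Qb$, with no good factor, and suppose that $[Y\to G]$ is defined over $\Qb$. If $x\in G(\Qb)$ and $\varphi(x)\in A(\Qb)$, then $\varphi(x)$ is a torsion point.
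\end{corollary}
\begin{proof}
The group $Y+\zz x$ has rank at most $t$ by Theorem B, and $Y$ has rank $t$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose that $M'=[\Lambda'\to J']$ is defined over $\Qb$. By \S\ref{sec.strict}, so are $[\Lambda'\to G]$ and the extension
\[ 0\to T_J\to[Y\to J']\to[Y\to G]\to0 . \]
The image of $\Lambda'$ in $G$ consists of algebraic points, and $\varphi$ maps it onto the image of $\Lambda$ in $A(\Qb)$. By Corollary \ref{cor.point} this last image is finite.

Let $\chi$ be a character of $T_J$. The push-out of the extension above by $\chi$ is a point $x_\chi\in G^\vee(\Qb)$. By (U3), $\varphi^\vee(x_\chi)$ is the class of $\chi_*J$, which lies in $A^\vee(\Qb)$. The dual $1$-motive $[X\to G^\vee]$ is defined over $\Qb$, and $A^\vee$ has no good factor. So Corollary \ref{cor.point} shows that this class is torsion.

Hence $J$ is isogenous to $T_J\times A$, and $M$ is isogenous to $[\Lambda\to T_J]\oplus[0\to A]$.
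\end{proof}

\subsubsection*{Totally degenerate varieties}
Let $A=\Gm^g/Y$ be defined over $\Qb$, for instance the Jacobian of a Mumford curve over a number field. Let $(q_{ij})$ be a basis of $Y$, and let $(u_1,\dots,u_g)$ lift a point of infinite order of $A(\Qb)$. By Corollary \ref{cor.point}, at least one of the numbers $q_{ij},u_i$ is transcendental.

\begin{remark}\label{rem.limit}
The rank of $\Gamma$ is used only at the end of Lemma \ref{lem.zero}. For $\Gamma=Y$ the number of points and the number of sections both grow like $S^t$. The sections are then the more numerous once $m$ is large, and the determinant cannot be formed.
\end{remark}

\section{The transcendence degree of the uniformization}

\subsection{Two results of Philippon}

We use the following special cases of \cite{Ph1}, Th\'eor\`eme 2.1 and \cite{Ph2}, Th\'eor\`eme 2.11. Both are proved there over $\Cp$ as well as over $\mathbb C$.

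\begin{theorem}[Philippon]\label{thm.mult}
Let $E\subset\mathbb P^l$ be a connected commutative algebraic group of dimension $h$ over $\Cp$, and let $W\subset\Lie E$ be a subspace. Suppose that a form of degree $n$, not identically zero on $E$, vanishes at $0$ to order greater than $h\nu$ along $W$. Then there is a connected algebraic subgroup $E'\ne E$ such that
\[ \binom{\nu+s}{s}\,n^{\dim E'}\le c\,n^h,\qquad s=\dim W/(W\cap\Lie E'). \]
The constant $c$ depends only on $h$, on the degree of $E$ and on the degrees of a complete system of addition formulas.
\end{theorem}

\begin{theorem}[Philippon]\label{thm.crit}
Let $z\in\Cp^j$ and $\alpha,\beta>0$. Suppose that for every large $n$ there is a finite family of polynomials in $\zz[Z_1,\dots,Z_j]$ such that:
\begin{enumerate}
\item their degrees and logarithmic heights are at most $n^\alpha$;
\item their values at $z$ have absolute value at most $\exp(-n^\beta/2)$;
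\item they have no common zero in a neighbourhood of $z$ independent of $n$.
\end{enumerate}
Then $\trdeg_\qq\qq(z)\ge\beta/\alpha-1$.
\end{theorem}

\subsection{Specializations}\label{sec.spec}

Let $A$ and $k$ be as in Theorem C. Put $E=G\times A$, and let $W\subset\Lie E$ be the graph of $d\varphi$. Both are defined over $k$. Choose a $k$-basis $\partial_1,\dots,\partial_g$ of $W$, viewed as commuting invariant derivations.

Embed $G$ and $A$ in projective spaces over $k$, and embed $E$ in $\mathbb P^l$ by the Segre map. Number the coordinates $X_i$ so that $X_0(0)\ne0$ and the functions $x_i=X_i/X_0$, $1\le i\le2g$, have independent differentials at $0$.

Choose a subring $R=\zz[z_1,\dots,z_j]$ of $k$ large enough for the following to hold.
\begin{itemize}
\item $G$ comes from an extension of a polarized abelian scheme over $R$ by a split torus.
\item $A$ comes from an abelian scheme over a finitely generated subring $R_0$ of $R\cap\Qb$.
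\item The isomorphism $d\varphi$, the basis $(\partial_i)$, the embedding and a complete system of addition formulas extend over $R$. All fibres have the same degree.
\item The zero section has an affine neighbourhood $\mathrm{Spec}\,R[\xi_1,\dots,\xi_f]$ on which $X_0$ does not vanish. The $x_i$ are among the $\xi$'s, and the $dx_i$ form a basis of the cotangent space along the zero section.
\end{itemize}
We identify homomorphisms $z'\colon R\to\Cp$ with points of $\Cp^j$. The inclusion is $z=(z_1,\dots,z_j)$.

\begin{lemma}\label{lem.nonzero}
There are a neighbourhood $\Omega$ of $z$ and a constant $c_3$ with the following property. Let $z'\in\Omega$ be a homomorphism, and let $P\in\zz[x_1,\dots,x_{2g}]$ be nonzero of degree at most $n$, where $n\ge1$. Then $z'(\partial^\tau P(0))\ne0$ for some $\tau\in\mathbb N^g$ with $|\tau|\le c_3n^2$.
\end{lemma}
\begin{proof}
If $z'$ is close to $z$, it agrees with $z$ on $R_0$, whose generators are algebraic. So the fibre $E_{z'}$ is $G_{z'}\times A$.

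Good reduction of a polarized abelian variety is an open condition on $\Cp$-points: it says that the moduli point is integral. So $G_{z'}$ is good for $z'$ close to $z$. These two conditions define $\Omega$.

By Lemma \ref{lem.product}, a connected subgroup $E'\ne E_{z'}$ is a product $H_1\times A_1$. Since $W_{z'}$ is the graph of an isomorphism,
\[ \dim(W_{z'}\cap\Lie E')\le\min(\dim H_1,\dim A_1)\le\tfrac12\dim E' . \]
In the notation of Theorem \ref{thm.mult}, this gives $0<2g-\dim E'\le2s$.

The $x_i$ are algebraically independent on $E_{z'}$, so $P$ does not vanish identically there. If it vanishes at $0$ to order greater than $2g\nu$ along $W_{z'}$, Theorem \ref{thm.mult} gives $\nu^s\le s!\,c\,n^{2s}$ with $1\le s\le g$. Here $c$ does not depend on $z'$. Hence $\nu=O(n^2)$, uniformly in $z'$.
\end{proof}

\subsection{Small derivatives}

\begin{proof}[Proof of Theorem C]
We first show that
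\begin{equation}\label{eq.weak}
\trdeg_\qq k\ge\frac{g+1}{t+2}-\frac12 .
\end{equation}
Since $R\subset\Qb_p$ is finitely generated, all our data are defined over a finite extension $K$ of $\qq_p$.

Put $\iota=(\mathrm{id},\varphi)\colon G\to E$. Every algebraic line bundle on $G$ comes from $B$, because $G\to B$ is a torsor under a split torus. Its algebraic sections have finite Fourier expansions. Together with (U2), this shows that the $\iota^*X_i$ are sections of $\pi^*\cQ$ for one line bundle $\cQ$ on $B$, and that $\|\iota^*X_i\|_r\le e^{c_0(1+r^2)}$.

As $g\ge t$, we can choose $\beta$ with $2<\beta<1+2(g+1)/(t+2)$. For large $n$, Lemma \ref{lem.box} provides a nonzero $P\in\zz[x_1,\dots,x_{2g}]$ of degree at most $n$ and logarithmic height at most $n^2$, such that
\[ \|\iota^*(X_0^nP)\|_0\le e^{-n^\beta}. \]
Fix a small polydisc around $0$ in $\Lie G$. On it the exponential converges, takes its values in $G_0$, and stays where $\|\iota^*X_0\|$ is bounded below. The function $P\circ\iota\circ\exp$ is then bounded there by $\exp(O(n)-n^\beta)$. Its derivatives at $0$, in the basis of $\Lie G$ given by the $\partial_i$, are the elements $\partial^\tau P(0)$ of $R$. Cauchy's inequalities and $\beta>2$ give, for large $n$,
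\begin{equation}\label{eq.values}
|\partial^\tau P(0)|\le\exp(-n^\beta/2)\qquad(|\tau|\le c_3n^2).
\end{equation}

Write once and for all each $\partial_i\xi_\ell$ as a polynomial over $\zz$ in $z$ and $\xi$, and each $\xi_\ell(0)$ as a polynomial over $\zz$ in $z$. Applying one derivation to a polynomial of degree $D$ in $(z,\xi)$ raises the degree by $O(1)$. It multiplies the sum of the absolute values of the coefficients by $O(D)$. Therefore $\partial^\tau P(0)=Q_\tau(z)$, where $Q_\tau\in\zz[Z_1,\dots,Z_j]$ has degree $O(n^2)$ and logarithmic height $O(n^2\log n)$ for $|\tau|\le c_3n^2$.

Consider the family formed by these $Q_\tau$ and by a fixed set of generators of the kernel of $\zz[Z_1,\dots,Z_j]\to R$. A common zero is a homomorphism $R\to\Cp$ which kills all the $\partial^\tau P(0)$ with $|\tau|\le c_3n^2$. By Lemma \ref{lem.nonzero} there is none in $\Omega$. By \eqref{eq.values}, Theorem \ref{thm.crit} applies with any $\alpha>2$. Letting $\alpha$ tend to $2$ and $\beta$ to its upper bound, we obtain \eqref{eq.weak}.

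Finally, the power $A^m$ also has no good factor. Its uniformization $G^m\to A^m$ has group and differential defined over the same field $k$. Applying \eqref{eq.weak} to $A^m$ gives
\[ \trdeg_\qq k\ge\frac{gm+1}{tm+2}-\frac12 \]
for every $m$, and the theorem follows as $m\to\infty$.
\end{proof}

\begin{corollary}
Let $A$ be a simple abelian variety over $\Qb$ of dimension $g$ and toric rank $t>0$. Either $G$ is not defined over $\Qb$, or the matrix of $d\varphi$ in algebraic bases has at least $g/t-1/2$ algebraically independent entries. \qed
\end{corollary}

\begin{thebibliography}{BDGP}

\bibitem[BDGP]{BDGP} K. Barr\'e-Sirieix, G. Diaz, F. Gramain, G. Philibert, \emph{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. 124 (1996), 1--9.

\bibitem[BCC]{BCC} A. Bertapelle, M. Candilera, V. Cristante, \emph{Monodromy of logarithmic Barsotti-Tate groups attached to $1$-motives}, J. reine angew. Math. 573 (2004), 211--234.

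\bibitem[Be]{Be} D. Bertrand, \emph{S\'eries d'Eisenstein et transcendance}, Bull. Soc. Math. France 104 (1976), 309--321.

\bibitem[BG]{BG} E. Bombieri, W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

\bibitem[BL]{BL} S. Bosch, W. L\"utkebohmert, \emph{Degenerating abelian varieties}, Topology 30 (1991), 653--698.

\bibitem[Fe]{Fe} P. Feng, \emph{Arithmetic tensor geometry and the cost of sharing information}, arXiv:2612.21913.

\bibitem[Fo]{Fo} T. J. Fonseca, \emph{Higher Ramanujan equations and periods of abelian varieties}, arXiv:1807.11044.

\bibitem[Gu]{Gu} W. Gubler, \emph{Non-archimedean canonical measures on abelian varieties}, Compositio Math. 146 (2010), 683--730.

\bibitem[La]{La} M. Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque 198--200 (1991), 209--230.

\bibitem[Ne]{Ne} Yu. V. Nesterenko, \emph{Modular functions and transcendence questions}, Sb. Math. 187 (1996), 1319--1348.

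\bibitem[NP]{NP} Yu. V. Nesterenko, P. Philippon (eds.), \emph{Introduction to Algebraic Independence Theory}, Lecture Notes in Math. 1752, Springer, 2001.

\bibitem[NSZ]{NSZ} K.-H. Nguyen-Dang, X. Shen, H. Zhao, \emph{Rigid analytic $1$-motives and conjugate uniformization of abeloid varieties}, arXiv:2608.25424.

\bibitem[Ph1]{Ph1} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986), 355--383; errata, 115 (1987), 397--398.

\bibitem[Ph2]{Ph2} P. Philippon, \emph{Crit\`eres pour l'ind\'ependance alg\'ebrique}, Publ. Math. IH\'ES 64 (1986), 5--52.

\bibitem[Rm]{Rm} K. Ramachandra, \emph{Contributions to the theory of transcendental numbers I, II}, Acta Arith. 14 (1968), 65--88.

\bibitem[Ra]{Ra} M. Raynaud, \emph{$1$-motifs et monodromie g\'eom\'etrique}, Ast\'erisque 223 (1994), 295--319.

\bibitem[Wa]{Wa} M. Waldschmidt, \emph{Groupes alg\'ebriques et grands degr\'es de transcendance}, Acta Math. 156 (1986), 253--302.

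\bibitem[Xi]{Xi} Li Xiang, \emph{Joint algebraic independence of Gamma values, prime logarithms, odd zeta and even beta values}, arXiv:2612.21001.

\end{thebibliography}
\end{document}
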